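\documentclass[11pt, a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\rs}{\mathbb{P}^1}
\newcommand{\teich}{\mathrm{Teich}}
\newcommand{\belf}{\mathrm{bel}(f)}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\card}{\mathrm{card\,}}
\newcommand{\julia}{\mathcal{J}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\ucal}{\mathcal{U}}
\newcommand{\vcal}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}

\title[Summability and rigidity with arbitrary postsingular set]{Summability and rigidity for finite type maps with arbitrary postsingular set}
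\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every summable singular orbit of a finite type map lowers the bound on the dimension of its Teichmüller space by one, whatever the closure of that orbit may be. This removes the approximation hypothesis from theorems of Makienko, Levin and Astorg. Our bound also counts indifferent cycles and Herman rings. We obtain Levin's transversality theorem for all rational maps other than the flexible Lattès maps. The proofs rest on the ergodic theory of the measure defined by an invariant quadratic differential.
\end{abstract}

\maketitle

\section{Introduction and statement of the main theorems}

We work with the class of dynamical systems introduced by Epstein in \cite{E1}. It contains the rational maps, and the entire and meromorphic functions with finitely many singular values. Throughout, $X$ is a compact Riemann surface with a Hermitian metric, and $W\subset X$ is a non-empty open set.

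\begin{defi}
A holomorphic map $f:W\to X$ has \emph{finite type} if it is constant on no component of $W$, extends holomorphically to no isolated point of $X\setminus W$, and is a covering over the complement of some finite set. The smallest such set is the set $S(f)$ of \emph{singular values}. The map is \emph{exceptional} if it is an automorphism of $X$, an endomorphism of a torus, or a flexible Lattès map.
\end{defi}

An orbit is called \emph{finite} if it is preperiodic or leaves $W$, and \emph{infinite} otherwise. The quasiconformal deformations of $f$ are parametrized by its Teichmüller space $\teich(f)$, a complex manifold of finite dimension \cite{McS,E1}. When this space is a point, $f$ is \emph{rigid}. Conjecturally, a non-exceptional map has no deformation supported on its Julia set $\julia(f)$. One approach to this conjecture is to show that expansion along a singular orbit obstructs deformations.

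\begin{defi}
A point $z$ is \emph{summable} if its orbit stays in $W$ and
$$\sum_{n\geq 0}\|Df^n(z)\|^{-1}<\infty.$$
\end{defi}

After work of Tsujii \cite{T} on real quadratic maps, summable singular values were shown to cause instability by Levin \cite{L1,L2}, Avila \cite{Av} and Makienko \cite{M1} in the rational case, and in \cite{DMS,MS,UZ} for some entire maps. For non-exceptional finite type maps, Astorg \cite{As} proved that
\begin{equation}\label{eq:astorg}
\dim\teich(f)\leq\card S(f)-p(f)-s(f).
\end{equation}
Here $p(f)$ counts the preperiodic singular values, and $s(f)$ counts the summable singular values with infinite orbit \emph{whose $\omega$-limit set is a $C$-compact}. A compact set is a $C$-compact if every continuous function on it is a uniform limit of functions holomorphic near it.

This restriction excludes, for instance, every dense orbit. For rational maps it can be avoided in special cases, such as a non-recurrent critical point \cite{M1}, or when all critical values in the Julia set are summable \cite{L3}. On the other hand, Levin \cite{L3} needs a second approximation hypothesis when the orbits accumulate on boundaries of Herman rings. The recent instability criteria of Cabrera and Makienko \cite{CM2} assume that the postcritical set carries no absolutely continuous invariant probability measure, and they leave aside the case where this set is the whole sphere.

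We show that no hypothesis on the $\omega$-limit sets is needed. The result is best stated in terms of the following counts.

\begin{defi}
A \emph{tail} is a class of singular values with infinite orbit, two values being equivalent when their orbits meet. A tail is \emph{summable} if these orbits contain a summable point. We write:
\begin{itemize}
\item $t(f)$ for the number of tails that are not summable;
\item $i(f)$ for the number of irrationally indifferent cycles plus the number of cycles of immediate parabolic basins;
\item $h(f)$ for the number of cycles of Herman rings.
\end{itemize}
\end{defi}

\begin{theoA}
Every non-exceptional finite type map $f:W\to X$ satisfies
$$\dim\teich(f)\leq t(f)-i(f)-h(f).$$
\end{theoA}

In particular, \eqref{eq:astorg} holds with $s(f)$ counting \emph{all} summable singular values with infinite orbit, and with $p(f)$ counting all singular values with finite orbit. If each singular value is summable or has a finite orbit, then $f$ is rigid.

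Theorem A is sharp in the following sense. Let $f$ be rational, and suppose that distinct tails in the Fatou set have distinct grand orbit closures. Let $n_{\mathrm{LF}}$ be the number of ergodic invariant line fields on $\julia(f)$, and $n_{\mathrm{irr}}$ the number of irrationally indifferent cycles. By the dimension formula of McMullen and Sullivan \cite{McS}, Theorem A then reads
$$n_{\mathrm{LF}}+n_{\mathrm{irr}}+2h(f)\leq\card\{\text{non-summable tails in }\julia(f)\}.$$
It is therefore an equality as soon as the tails in $\julia(f)$ are summable.

Our second result concerns transversality. Let $(f_\lambda)$ be a holomorphic family of rational maps with $f_0=f$. A dot denotes the derivative at $\lambda=0$ in a given direction, and $\eta=Df^{-1}\cdot\dot f$ is the associated meromorphic vector field.

\begin{theoB}
Let $f$ be a rational map of degree at least $2$ that is not a flexible Lattès map, and let $v_1,\dots,v_s$ be distinct summable critical values. There is a holomorphic family $(f_\lambda)$, defined for $\lambda$ near $0\in\C^s$, along which the critical points keep their multiplicities and the critical values move holomorphically, such that
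$$\vcal:\C^s\to\bigoplus_{j=1}^sT_{v_j}\rs,\qquad
\dot\lambda\mapsto\Big(\dot v_j+\sum_{k\geq0}(f^k)^*\eta(v_j)\Big)_{1\leq j\leq s}$$
is an isomorphism.
\end{theoB}

This is the theorem of Levin \cite{L2,L3}, in the form given in \cite[Theorem B]{As}, without any assumption on $\omega$-limit sets, line fields or critical relations. By the chain rule, the $j$-th component of $\vcal$ is the limit of $Df^n(v_j)^{-1}\cdot\partial_\lambda\big(f_\lambda^n(v_j(\lambda))\big)$. So the functions $\lambda\mapsto f^n_\lambda(v_j(\lambda))$ do not form a normal family. Thus a rational map with a summable critical value is never $J$-stable (for flexible Lattès maps this is classical).

As in \cite{L1,M1,L2,As}, a failure of either theorem produces a non-zero quadratic differential $q$ fixed by the pushforward operator $f_*$. In those papers, the approximation hypothesis serves to show that $q$ cannot live on the postsingular set. We study the invariant measure $|q|$ instead, and prove the following.

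\begin{theoC}
Let $f$ be a non-exceptional finite type map, and let $q$ be a quadratic differential of class $L^p$ on $X$, with $p>1$, such that $f_*q=q$. Then $f^*q=q$ almost everywhere on $\{q\neq0\}$, and $f$ is injective on this set once a null set is removed.
\end{theoC}

The differential produced by a summable orbit must acquire a pole at a singular value. A monodromy argument shows that this cannot happen when $f$ is injective on $\{q\neq 0\}$.

The ideal statement would discount every tail in the Julia set, summable or not, and would settle the line field conjecture. We do not prove it, and we do not know whether $\|Df^n(v)\|\to\infty$ is enough for a tail to be discounted. Nor do we exclude the injective case of Theorem C on the Julia set for arbitrary $q$, as is expected (see \cite{M2}). We exclude it for the differentials needed here.

\subsection*{Outline}
Section \ref{sec:def} states the results that we quote and reduces Theorem A to the construction of linear relations. Section \ref{sec:diff} builds the quadratic differentials that supply these relations. In Section \ref{sec:rig} we prove Theorem C and deduce that the relations are independent. Theorems A and B are proved in Sections \ref{sec:A} and \ref{sec:B}.

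\section{Deformation spaces and line fields}\label{sec:def}

From now on $f:W\to X$ is a non-exceptional finite type map, and $S=S(f)$.

For a measurable quadratic differential $q$, we put $f_*q=\sum_g g^*q$, the sum being over the local inverse branches of $f$. We write $\nabla_f=\mathrm{Id}-f_*$. The operator $f_*$ only depends on $q_{|W}$, and it does not increase the norm $\|q\|=\int_X|q|$.

Let $\belf$ be the space of bounded Beltrami differentials $\mu$ such that $f^*\mu=\mu$ on $W$ and $\mu=0$ on $X\setminus W$. A change of variables gives
\begin{equation}\label{eq:dual}
\int_X\nabla_fq\cdot\mu=0\qquad\text{for } q\in L^1,\ \mu\in\belf.
\end{equation}

For a finite set $A\subset X$, let $Q(X,A)$ be the space of meromorphic quadratic differentials whose poles are simple and lie in $A$. These are exactly the integrable differentials that are holomorphic off $A$. If $\card A\geq3$ and $X$ has genus $\gamma$, the Riemann--Roch theorem gives
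\begin{equation}\label{eq:rr}
\dim Q(X,A)=3\gamma-3+\card A,\qquad H^1\big(X,K_X^{2}(A)\big)=0.
\end{equation}

\begin{theo}[\cite{E1}]\label{th:rep}
The map $f$ has infinitely many repelling periodic points, and they are dense in $\julia(f)$.
\end{theo}

We fix a finite union $Z$ of repelling cycles with $\card Z\geq3$.

\begin{theo}[{\cite[Theorem 3 of the arXiv version]{As}}]\label{th:imm}
The natural map from $\teich(f)$ to Epstein's deformation space $\mathrm{Def}_Z^{Z\cup S}(f)\subset\teich(X,Z\cup S)$ is an immersion. In particular, $\dim\teich(f)$ is the rank of the linear map
$$\belf\to Q(X,Z\cup S)^*,\qquad\mu\mapsto\Big(\phi\mapsto\int_X\phi\cdot\mu\Big).$$
\end{theo}

\begin{lem}\label{lem:count}
Let $B\supset Z\cup S$ be finite, and let $\ncal\subset Q(X,B)$ be a subspace annihilated by $\belf$. Then $\dim\teich(f)\leq\dim Q(X,B)-\dim\ncal$.
\end{lem}

\begin{proof}
The linear map of Theorem \ref{th:imm} factors through $(Q(X,B)/\ncal)^*$.
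\end{proof}

A point $x\in\julia(f)$ is \emph{conical} if, for some $r>0$ and infinitely many $n$, the ball $B(f^n(x),r)$ carries a univalent branch of $f^{-n}$ sending $f^n(x)$ to $x$. An \emph{invariant line field} is a non-zero $\mu\in\belf$ whose modulus takes only the values $0$ and $1$.

\begin{theo}[\cite{Mc,MR}]\label{th:conical}
A non-exceptional finite type map has no invariant line field supported on its set of conical points.
\end{theo}

For rational maps this is in \cite[Chapter 3]{Mc}. Mayer and Rempe \cite{MR} prove it for Ahlfors islands maps, a class that contains the finite type maps.

\section{Quadratic differentials attached to orbits and cycles}\label{sec:diff}

If $q$ is locally integrable, $\dbar q$ denotes the functional $\xi\mapsto\int q\cdot\dbar\xi$ on smooth, compactly supported vector fields. In a chart where $q=\varphi\,dz^2$, it is a constant multiple of $\partial\varphi/\partial\bar z$. As in \cite{As}, we deal with the case where $\dbar q$ is a measure $u$ with values in $T^*X$. An atom of $u$ is then a covector. If $\int\|Df\|^{-1}d|u|<\infty$, the measure $f_*u$ is defined by $\langle f_*u,\xi\rangle=\langle u,f^*\xi\rangle$.

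\begin{lem}\label{lem:cauchy}
\begin{enumerate}
\item If $\partial\varphi/\partial\bar z=\pi\omega$ is a finite measure near $0\in\C$, then $\varphi$ is of class $L^p$ near $0$ for all $p<2$. Moreover $r\varphi(rz)\to\omega(\{0\})/z$ in $L^1_{\mathrm{loc}}(\C)$ as $r\to0$.
\item Let $(\varphi_n)$ be bounded in $L^1_{\mathrm{loc}}(\Omega)$, with $\Omega\subset\C$ open. If the total variation of $\partial\varphi_n/\partial\bar z$ tends to $0$ on compact sets, then a subsequence converges in $L^1_{\mathrm{loc}}(\Omega)$ to a holomorphic function.
\end{enumerate}
\end{lem}

\begin{proof}
Locally, $\varphi$ is the sum of a holomorphic function and of the Cauchy transform $\int(z-w)^{-1}d\omega(w)$. The local $L^p$ norm of the latter, for $p<2$, is bounded by a constant times the total variation of $\omega$. This gives the first claim of (1), and also (2) by Montel's theorem.

After rescaling, the Cauchy transform becomes $\int(z-w/r)^{-1}d\omega(w)$. The $L^1$ norm of $(z-w/r)^{-1}$ on a fixed disk is uniformly bounded, and it tends to $0$ if $w\neq0$. Dominated convergence finishes the proof.
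\end{proof}

\subsection*{Indifferent cycles}
Fix a finite, possibly empty, union $\ccal$ of indifferent cycles. Consider one of them, with multiplier $\theta$. If it is parabolic, let $\beta$ be the order of $\theta$, and let $\nu$ be the number of cycles of its immediate basins. Otherwise put $\beta=\nu=1$. Let $e=\beta\nu$.

By the usual normal form, there are coordinates $z$ centered at the points of the cycle in which every step of the cycle is the identity, except one, which reads
\begin{equation}\label{eq:normal}
z\mapsto\theta z\,(1+O(z^e)).
\end{equation}
Let $D_r$ be the union of the disks $\{|z|<r\}$ around the points of $\ccal$. We fix a small $r_0$ and put $D=D_{r_0}$. We may assume that $f$ is injective on $D_{8r_0}$ and that the metric is $|dz|$ there, since summability and conicality do not depend on the metric.

For each cycle and each $0\leq j<\nu$, take the differential equal to $dz^2/z^{2+j\beta}$ on the components of $D$ that meet this cycle, and to $0$ elsewhere. Let $\pcal$ be the span of all these differentials. They represent some of Epstein's invariant divergences \cite{E2}. Since $\theta^{j\beta}=1$ and $2+j\beta\leq e+1$, formula \eqref{eq:normal} shows that each $\sigma\in\pcal$ satisfies
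\begin{equation}\label{eq:sigma}
\sigma=O(|z|^{-e-1}),\qquad\nabla_f\sigma=O(|z|^{-1})
\end{equation}
near $\ccal$. Both are bounded away from $\ccal$.

\begin{defi}
A quadratic differential is \emph{tame} if it has the form $q=\sigma+q'$, with $\sigma\in\pcal$ and $q'\in L^p$ for some $p>1$. We then write $q_r=\one_{X\setminus D_r}q$, which is integrable.
\end{defi}

\begin{lem}\label{lem:trunc}
If $q$ is tame, then $\nabla_fq$ is integrable and $\|\nabla_fq_r-\nabla_fq\|\to0$ as $r\to0$. In particular, $\nabla_fq$ is annihilated by $\belf$.
\end{lem}

\begin{proof}
Integrability follows from \eqref{eq:sigma}. Clearly $\|\nabla_f(\one_{D_r}q')\|\to0$. Next,
$$\nabla_f(\one_{D_r}\sigma)=\one_{D_r}\nabla_f\sigma+(\one_{D_r}-\one_{f(D_r)})f_*\sigma.$$
The first term tends to $0$ in $L^1$. The second is $O(r^{-e-1})$ on a set of area $O(r^{e+2})$, and vanishes elsewhere. The last claim follows from \eqref{eq:dual}.
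\end{proof}

\subsection*{Singular orbits}
For each tail, choose a point $b$ common to the orbits of all its members. Take it so late that neither $b$ nor its iterates lie in $S$; then none of them is critical. Let $A$ consist of $Z$, $\ccal$, the finite singular orbits, and the points of the infinite singular orbits that strictly precede the points $b$. Let $B$ be the union of $A$ and the points $b$. Then
$$S\subset A,\qquad f(A\cap W)\subset B,$$
and $\card(B\setminus A)$ is the number of tails. The orbits of the points $b$ are disjoint from $A$ and from one another.

If the tail of $b$ is summable, then $b$ is summable. We choose a non-zero covector $\omega_b\in T_b^*X$, regard it as an atom, and put
$$u_b=\sum_{k\geq0}f_*^k\omega_b.$$
This is a finite measure, $\int\|Df\|^{-1}d|u_b|<\infty$, and $u_b-f_*u_b=\omega_b$.

\subsection*{Herman rings}
Fix finitely many cycles of Herman rings. In each of them, choose linearizing coordinates $w$ in which every step is a rotation, and the circles $\{|w|=R\}$ for one value of $R$. Near these circles, the differential $\one_{\{|w|>R\}}\,dw^2/w^2$ is invariant. Its $\dbar$ is therefore a non-zero finite measure without atoms, carried by the circles and fixed by $f_*$. (Invariant measures on rotation domains also appear in \cite{CM2}.) Let $\Gamma$ be the union of all the chosen circles.

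Let $\ucal$ be the span of these measures and of the $u_b$. For each $u\in\ucal$, we have $\int\|Df\|^{-1}d|u|<\infty$, and $u-f_*u$ is supported in $B$.

\begin{defi}
Let $\ecal$ be the space of differentials $q\in\pcal+L^1$ such that, on $X\setminus A$, $\dbar q$ agrees with an element of $\ucal$.
\end{defi}

\begin{prop}\label{prop:E}
Every $q\in\ecal$ is tame, and on $X\setminus\ccal$ the distribution $\dbar q$ is the sum of an element of $\ucal$ and of atoms in $A$. Moreover,
$$\dim\ecal=\dim Q(X,A)+\dim\pcal+\dim\ucal\qquad\text{and}\qquad\nabla_f\ecal\subset Q(X,B).$$
\end{prop}

\begin{proof}
An element $q\in\ecal$ determines a pair $(\sigma,u)\in\pcal\times\ucal$. Given such a pair, form local models by solving $\dbar q=u$ with a Cauchy transform, and adding $\sigma$ near the points of $\ccal$. The elements of $\ecal$ with data $(\sigma,u)$ are those that differ from these models by local sections of $K_X^2(A)$. This gives the first two claims. The obstruction to gluing the models lies in the group $H^1(X,K_X^2(A))$, which vanishes. So $q\mapsto(\sigma,u)$ is onto, and its kernel is $Q(X,A)$.

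Now let $\xi$ be a smooth vector field supported in a disk $\Delta\Subset X\setminus B$. The components $V$ of $f^{-1}(\Delta)$ avoid $A$ and are mapped conformally onto $\Delta$. Hence
$$\int_Xf_*q\cdot\dbar\xi=\sum_V\int_Vq\cdot\dbar(f^*\xi)=\langle f_*u,\xi\rangle=\langle u,\xi\rangle=\int_Xq\cdot\dbar\xi.$$
Thus $\nabla_fq$ is holomorphic off $B$. It is integrable by Lemma \ref{lem:trunc}.
\end{proof}

\section{Infinitesimal rigidity through ergodic theory}\label{sec:rig}

The goal of this section is to prove that $\nabla_f$ is injective on $\ecal$. Throughout the section, $q$ is a tame differential with $f_*q=q$. We put $E=\{q\neq0\}$ and $|q|=\rho\,dm$, where $m$ is the area measure. Statements about measurable objects hold up to null sets.

\subsection*{The invariant measure}
For integrable $q$, the next proposition is the equality case of Thurston's contraction principle; see \cite{DH} and \cite[Proposition 4.4]{CM1}.

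\begin{prop}\label{prop:measure}
The $\sigma$-finite measure $|q|$ is carried by $W$, invariant and conservative. We have $f(E)\subset E$, and there is a function $\kappa:E\to[1,\infty)$ such that
$$f^*q=\kappa\,q\ \text{ on }E,\qquad\sum_{x\in E\cap f^{-1}(y)}\frac1{\kappa(x)}=1\ \text{ for }y\in E.$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:trunc}, $\epsilon_r=\|\nabla_fq_r\|$ tends to $0$. We have
\begin{equation}\label{eq:balance}
|q_r|(X\setminus W)+\int_X\big(f_*|q_r|-|f_*q_r|\big)=\|q_r\|-\|f_*q_r\|\leq\epsilon_r,
\end{equation}
and the integrand is non-negative. Fatou's lemma gives $|q|(X\setminus W)=0$ and $f_*|q|=|f_*q|=|q|$. So equality holds in the triangle inequality for the sum $q=\sum_gg^*q$. Each term is then a non-negative multiple of $q$. This gives $f(E)\subset E$ and the function $\kappa$.

By \eqref{eq:balance}, the signed measure $|q_r|-f_*|q_r|$ has total variation at most $2\epsilon_r$. Suppose that the sets $f^{-n}(Y)$, $n\geq0$, are pairwise disjoint. As $|q_r|$ is finite, $|q_r|(f^{-n}(Y))\to0$. Therefore
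$$|q_r|(Y)=\sum_{n\geq0}\big(|q_r|-f_*|q_r|\big)(f^{-n}(Y))\leq2\epsilon_r.$$
Letting $r\to0$ gives $|q|(Y)=0$, which is conservativity.
\end{proof}

Write $\kappa_n(x)=\kappa(x)\cdots\kappa(f^{n-1}(x))$, with $\kappa_0=1$. For $x\in E$,
\begin{equation}\label{eq:cocycle}
\|Df^n(x)\|^2=\kappa_n(x)\,\frac{\rho(x)}{\rho(f^n(x))}.
\end{equation}

\subsection*{Expansion along typical orbits}
We will show that typical points are conical unless $\kappa\equiv1$. The idea of pulling back disks along typical orbits comes from Pesin theory (see \cite{Led} for rational maps). In our situation $\|Df\|$ may be unbounded and $|q|$ may be infinite, so we argue directly.

Choose two closed disks in $W$ with disjoint images. Let $r_1>0$ be smaller than the injectivity radius of $X$ and than half the distance between these images. Put $\delta(y)=\min(r_1,\mathrm{dist}(y,S))$. For $x\in W\setminus f^{-1}(S)$, let
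$$N(x)=\begin{cases}|z(x)|^{e-1}&\text{if }x\in D,\\ 1/\delta(f(x))&\text{otherwise.}\end{cases}$$

\begin{lem}\label{lem:dist}
There are $c,M>0$ with the following property. If $\tau>0$ and $N(x)\tau+\tau^2\leq c$, then the inverse branch $g$ with $g(f(x))=x$ is defined and univalent on $B(f(x),\tau)$. The oscillation of $\log\|Dg\|$ on this ball is at most $M(N(x)\tau+\tau^2)$.
\end{lem}

\begin{proof}
Let $x\in D$. By \eqref{eq:normal}, $g$ is defined on a fixed neighborhood of the cycle and $g''/g'=O(|z|^{e-1})$. The oscillation is thus $O\big(\tau(|z(x)|+\tau)^{e-1}\big)$. This is $O(N(x)\tau)$ if $e=1$, and $O(N(x)\tau+\tau^2)$ if $e\geq2$.

Let $x\notin D$ and $y=f(x)$. Then $g$ is univalent on $B(y,\delta(y))$, and its image misses one of the two chosen disks. The complement of such a disk is hyperbolic, so the Schwarz lemma gives $\|Dg\|=O(1/\delta(y))$ on $B(y,\delta(y)/2)$, uniformly in $x$. Hence, for a uniform $c'>0$, the image $g(B(y,c'\delta(y)))$ lies in one of finitely many fixed charts. Koebe's theorem in these charts bounds the oscillation by $O(\tau/\delta(y))$ when $\tau\leq c'\delta(y)/2$.
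\end{proof}

\begin{lem}\label{lem:int}
The function $\psi=N\cdot(\rho\circ f)^{-1/2}+(\rho\circ f)^{-1}$ belongs to $L^1(|q|)$.
\end{lem}

\begin{proof}
Write $q=\sigma+q'$ with $q'\in L^p$ and $1<p<2$. By invariance, the integral of $(\rho\circ f)^{-1}$ equals $\int_E\rho^{-1}d|q|=m(E)$. It remains to treat the first term of $\psi$.

On $D$, the derivative of $f$ is bounded, so \eqref{eq:cocycle} gives $\rho\cdot(\rho\circ f)^{-1/2}=O(\rho^{1/2})$. By \eqref{eq:sigma}, $N\rho^{1/2}$ is bounded there by a constant times $|z|^{(e-3)/2}+|q'|^{1/2}$. This is integrable because $e\geq1$.

Outside $D$, write $f_*(\one_{X\setminus D}|q|)=\rho_1\,dm$. As $\rho_1\leq\rho$,
$$\int_{X\setminus D}N\cdot(\rho\circ f)^{-1/2}\,d|q|=\int_E\frac{\rho_1}{\delta\,\rho^{1/2}}\,dm\leq\int_X\frac{\rho_1^{1/2}}{\delta}\,dm.$$
All the terms $g^*q$ have the same argument. So $\rho_1\,dm$ is the modulus of
$$f_*(\one_{X\setminus D}q)=q-f_*(\one_Dq)=\nabla_f\sigma+q'-f_*(\one_Dq'),$$
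which belongs to $L^p$. Hence $\rho_1^{1/2}\in L^{2p}$. The exponent conjugate to $2p$ is less than $2$, and $1/\delta$ is integrable to that power. Hölder's inequality concludes.
\end{proof}

\begin{theo}\label{th:inj}
We have $\kappa=1$ on $E$. Thus $f^*q=q$ on $E$, and almost every point of $E$ has exactly one preimage in $E$.
\end{theo}

Taking $\ccal=\emptyset$, this is Theorem C.

\begin{proof}
Suppose not. There are $\epsilon>0$ and a set $Y\subset E$ of positive area on which $\rho$ is bounded and $\kappa^{-1/2}\leq1-\epsilon$. Note that $|q|(Y)<\infty$.

Let $x\in Y$ be a typical point and $x_n=f^n(x)$. By conservativity, the orbit of $x$ returns to $Y$ infinitely often. By Lemma \ref{lem:int} and Hopf's ratio ergodic theorem (see \cite{Aa}), there is $L=L(x)<\infty$ such that
\begin{equation}\label{eq:hopf}
\sum_{k<n}\psi(x_k)\leq L\sum_{k<n}\one_Y(x_k)\qquad\text{for all }n\geq1.
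\end{equation}
Define
$$\Sigma_n=\sum_{k<n}\kappa_{n-k-1}(x_{k+1})^{-1/2}\,\psi(x_k).$$
Then $\Sigma_0=0$ and
$$\Sigma_{n+1}=\kappa(x_n)^{-1/2}\Sigma_n+\psi(x_n)\leq\Sigma_n-\epsilon\one_Y(x_n)\Sigma_n+\psi(x_n).$$
Summing these inequalities and using \eqref{eq:hopf}, we get
$$\epsilon\sum_{k<n}\one_Y(x_k)\Sigma_k\leq L\sum_{k<n}\one_Y(x_k).$$
So there are $K\geq1$ and infinitely many $n$ such that $\rho(x_n)\leq K$ and $\Sigma_n\leq K$.

Fix such an $n$, and put $d_k=\|Df^{n-k}(x_k)\|^{-1}$ for $0\leq k\leq n$. By \eqref{eq:cocycle},
$$d_{k+1}^2=\frac{\rho(x_n)}{\kappa_{n-k-1}(x_{k+1})\,\rho(x_{k+1})}.$$
Since $\kappa\geq1$, it follows that
$$\sum_{k<n}\big(N(x_k)d_{k+1}+d_{k+1}^2\big)\leq K\Sigma_n\leq K^2.$$
Choose $r\leq\min(1/2,r_1)$, independent of $n$, such that $2rK^2\leq\min(c,M^{-1}\log2)$. With $\tau_k=2rd_k$, we obtain
\begin{equation}\label{eq:small}
\sum_{k<n}\big(N(x_k)\tau_{k+1}+\tau_{k+1}^2\big)\leq\min(c,M^{-1}\log2).
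\end{equation}

We claim that for each $k\leq n$ there is a univalent branch $G_k$ of $f^{-(n-k)}$ on $B(x_n,r)$, with $G_k(x_n)=x_k$, such that the oscillation of $\log\|DG_k\|$ is at most
$$M\sum_{k\leq j<n}\big(N(x_j)\tau_{j+1}+\tau_{j+1}^2\big).$$
This is clear for $k=n$. If it holds for $k+1$, then $\|DG_{k+1}\|\leq2d_{k+1}$ by \eqref{eq:small}. So the image of $G_{k+1}$ lies in $B(x_{k+1},\tau_{k+1})$, and Lemma \ref{lem:dist} at $x_k$ gives the claim for $k$.

Along our times $n$, we also have $\|Df^n(x)\|\to\infty$, by \eqref{eq:cocycle} and because $\kappa_n(x)\to\infty$. Hence $x\in\julia(f)$, and the branches $G_0$ show that $x$ is conical. So the grand orbit of $Y$ consists, up to a null set, of conical points.

Finally, $\mu_0=\bar q/|q|$ satisfies $f^*\mu_0=\mu_0$ on $E$, since $\kappa>0$. At a point of the grand orbit of $Y$, the pullback $(f^n)^*\mu_0$ is thus defined and independent of $n$ for large $n$. Extended by $0$, it is an invariant line field supported on conical points. This contradicts Theorem \ref{th:conical}.
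\end{proof}

\subsection*{Poles}
In general, $f_*$ creates poles at the singular values. The next proposition says that injectivity on $E$ prevents this. Its proof treats critical and asymptotic values together.

\begin{prop}\label{prop:pole}
Suppose moreover that $q\in\ecal$. If $\dbar q$ has an atom at $y\in X\setminus\ccal$, then it has an atom at some point of $f^{-1}(y)$.
\end{prop}

\begin{proof}
Suppose that it has none. Let $\Delta$ be a coordinate disk, with coordinate $z$ centered at $y$, whose closure meets $B$ at most at $y$. Put $\Delta^*=\Delta\setminus\{y\}$. The set $f^{-1}(\Delta^*)$ avoids $A$, so $\dbar q$ agrees on it with some $u\in\ucal$. Each component $V$ of $f^{-1}(\Delta^*)$ is a covering of $\Delta^*$, of degree $k_V\in\{1,2,\dots,\infty\}$. On $\Delta$ we split $q$ as
$$q=q^{(1)}+q^{(2)},\qquad q^{(1)}=\sum_{k_V=1}f_*(\one_Vq),\qquad q^{(2)}=\sum_{k_V\geq2}f_*(\one_Vq).$$
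These series converge in $L^1(\Delta)$, because $|q|(f^{-1}(\Delta))=|q|(\Delta)<\infty$.

If $k_V=1$, the inverse of $f_{|V}$ is injective on $\Delta^*$, so it extends univalently to $\Delta$. Its value at $y$ lies in $W$, since $f$ has no isolated removable singularity. By assumption, $\dbar q$ has no atom at that point. Therefore $\dbar q^{(1)}=\sum_{k_V=1}f_*(\one_Vu)$ on $\Delta$, a finite measure with no atom at $y$. So $\dbar q^{(2)}$ is a finite measure with an atom at $y$. Writing $q^{(2)}=\varphi\,dz^2$, Lemma \ref{lem:cauchy}(1) gives
\begin{equation}\label{eq:blow}
r\varphi(rz)\to a/z\quad\text{in }L^1_{\mathrm{loc}}(\C),\qquad a\neq0.
\end{equation}

For $k_V\geq2$, put $\alpha_V=\lfloor k_V/2\rfloor/k_V$ if $k_V$ is finite, and $\alpha_V=1/2$ otherwise. Then $\frac13\leq\alpha_V\leq\frac12$, and $(z\circ f)^{\alpha_V}$ has a single-valued holomorphic branch $\chi_V$ on $V$. Define $H_r$ on $\Delta^*$ by
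$$H_r\,dz^2=\sum_{k_V\geq2}f_*\big(r^{-\alpha_V}\chi_V\one_Vq\big).$$
By Theorem \ref{th:inj}, almost every point has at most one preimage at which $q\neq0$. Hence
\begin{equation}\label{eq:modulus}
|H_r(z)|=|z/r|^{\alpha(z)}\,|\varphi(z)|\qquad\text{for some }\alpha(z)\in[\tfrac13,\tfrac12].
\end{equation}
Fix $R>1$. As the $\chi_V$ are holomorphic, the total variation of $\partial H_r/\partial\bar z$ on $\{r/R<|z|<rR\}$ is at most a constant times
$$R^{1/2}\int_{f^{-1}(\{0<|z|<rR\})}\|Df\|^{-1}\,d|u|.$$
This tends to $0$ with $r$. Passing from $H_r(z)$ to $rH_r(rz)$ preserves the total variation of the $\bar z$-derivative on corresponding annuli.

By \eqref{eq:blow} and \eqref{eq:modulus}, the functions $rH_r(rz)$ are bounded in $L^1_{\mathrm{loc}}(\C^*)$. By Lemma \ref{lem:cauchy}(2), a subsequence converges to a holomorphic function $H$ on $\C^*$, and
$$\min(|z|^{1/3},|z|^{1/2})\leq|zH(z)/a|\leq\max(|z|^{1/3},|z|^{1/2}).$$
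By the upper bound, $zH$ is entire, vanishes at $0$ and grows sublinearly. So it vanishes identically, which contradicts the lower bound.
\end{proof}

\begin{theo}\label{th:main}
The operator $\nabla_f$ is injective on $\ecal$.
\end{theo}

\begin{proof}
Let $q\in\ecal$ satisfy $\nabla_fq=0$, and let $u\in\ucal$ be the associated measure. Suppose that some $u_b$ has a non-zero coefficient in $u$. Then $\dbar q$ has an atom at $b$. No iterated preimage of $b$ lies in $\ccal$, so Proposition \ref{prop:pole} yields an infinite backward orbit $y_1,y_2,\dots$ of $b$ consisting of atoms. Since $b$ is not periodic, the $y_k$ are distinct, and none of them is on the forward orbit of $b$. Nor are they on the orbit chosen for another tail. By Proposition \ref{prop:E}, they all lie in the finite set $A$, which is absurd.

Therefore $u$ is carried by $\Gamma$, and $q$ is meromorphic on $X\setminus\Gamma$. Let $\Omega$ be a component of $X\setminus\Gamma$. It meets $\julia(f)$: either $\Omega=X$, or $\Omega$ contains half of a Herman ring together with a boundary point of that ring. By Theorem \ref{th:rep}, $\Omega$ contains a repelling periodic point $x$. Let $\ell$ be its period and $\theta$ its multiplier.

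Suppose that $q$ does not vanish identically on $\Omega$. Then $\Omega\subset E$ up to a null set, and Theorem \ref{th:inj} gives $(f^\ell)^*q=q$ near $x$. Let $k$ be the order of $q$ at $x$. Since $x\notin\ccal$, we have $k\geq-1$. Comparing leading terms gives $\theta^{k+2}=1$, contrary to $|\theta|>1$. So $q=0$.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

\begin{proof}
Choose finitely many indifferent cycles and finitely many cycles of Herman rings, and carry out the constructions of Section \ref{sec:diff}. Let $i'\leq i(f)$ and $h'\leq h(f)$ be the contributions of the chosen cycles, and let $s'$ be the number of summable tails. Then
$$\dim\pcal=i',\qquad\dim\ucal=s'+h',\qquad\card(B\setminus A)=t(f)+s'.$$

Put $\ncal=\nabla_f\ecal$. By Proposition \ref{prop:E} and Lemma \ref{lem:trunc}, it is a subspace of $Q(X,B)$ annihilated by $\belf$. By Theorem \ref{th:main},
$$\dim\ncal=\dim\ecal=\dim Q(X,A)+i'+s'+h'.$$
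Lemma \ref{lem:count} and \eqref{eq:rr} now give
$$\dim\teich(f)\leq\card(B\setminus A)-i'-s'-h'=t(f)-i'-h'.$$
This holds for every finite choice of cycles. Hence $i(f)$ and $h(f)$ are finite, and the theorem follows.
\end{proof}

\section{Proof of Theorem B}\label{sec:B}

Here $W=X=\rs$. We use Section \ref{sec:diff} with $\ccal=\Gamma=\emptyset$.

Let $\mathcal{T}$ be the space of pairs $(\zeta,\zeta')$ of smooth vector fields on $\rs$ such that $\zeta$ is holomorphic near $B$ and $\dbar\zeta'=f^*\dbar\zeta$. Every smooth $\zeta$ that is holomorphic near $B$ belongs to such a pair, because $f^*\dbar\zeta$ is smooth and $H^1(\rs,T\rs)=0$. Define
$$\mathcal{L}:\mathcal{T}\to\bigoplus_{j=1}^sT_{v_j}\rs,\qquad
\mathcal{L}(\zeta,\zeta')=\Big(\sum_{k\geq0}(f^k)^*(\zeta-\zeta')(v_j)\Big)_{1\leq j\leq s}.$$
The series converge absolutely by summability.

\begin{lem}\label{lem:onto}
The map $\mathcal{L}$ is surjective.
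\end{lem}

\begin{proof}
Let $\omega_j\in T^*_{v_j}\rs$ be covectors such that $(\omega_1,\dots,\omega_s)$ annihilates the image of $\mathcal{L}$. Put $u=\sum_j\sum_{k\geq0}f_*^k\omega_j$. Then $\langle u,\zeta-\zeta'\rangle=0$ for all $(\zeta,\zeta')\in\mathcal{T}$.

Taking $\zeta=0$, we see that $u$ annihilates the holomorphic vector fields. By Serre duality and Lemma \ref{lem:cauchy}, $u=\dbar q$ for an integrable quadratic differential $q$. The measure $u$ is a combination of the $u_b$ and of atoms in $A$, so $q\in\ecal$. For $(\zeta,\zeta')\in\mathcal{T}$,
$$\int_{\rs}\nabla_fq\cdot\dbar\zeta=\int_{\rs}q\cdot\dbar(\zeta-\zeta')=\langle u,\zeta-\zeta'\rangle=0.$$
Now $\nabla_fq\in Q(\rs,B)$, and the values of $\zeta$ on $B$ are arbitrary. Hence $\nabla_fq$ has no pole, and so it vanishes. Theorem \ref{th:main} gives $q=0$. Then $u=0$, and $\sum_j\omega_j=u-f_*u=0$. The $v_j$ being distinct, every $\omega_j$ is zero.
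\end{proof}

\begin{proof}[Proof of Theorem B]
Choose pairs $(\zeta_j,\zeta_j')\in\mathcal{T}$, $1\leq j\leq s$, whose images under $\mathcal{L}$ form a basis. For small $\lambda\in\C^s$, put $\mu_\lambda=\sum_j\lambda_j\dbar\zeta_j$. The Ahlfors--Bers theorem provides quasiconformal homeomorphisms $\phi_\lambda$ and $\psi_\lambda$, with Beltrami coefficients $\mu_\lambda$ and $f^*\mu_\lambda$, which depend holomorphically on $\lambda$ and equal the identity at $\lambda=0$. After composing them with holomorphic families of Möbius maps, we may assume that their derivatives in $\lambda_j$ at $0$ are $\zeta_j$ and $\zeta_j'$.

The maps $f_\lambda=\phi_\lambda\circ f\circ\psi_\lambda^{-1}$ form a holomorphic family of rational maps. Their critical points have the same multiplicities as those of $f$, and their critical values are the points $\phi_\lambda(v)$, $v\in S$.

Given a direction $\dot\lambda$, let $(\zeta,\zeta')=\sum_j\dot\lambda_j(\zeta_j,\zeta_j')$. Differentiating $f_\lambda\circ\psi_\lambda=\phi_\lambda\circ f$ gives $\eta=f^*\zeta-\zeta'$. Also $\dot v_j=\zeta(v_j)$. Therefore
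$$\dot v_j+\sum_{k\geq0}(f^k)^*\eta(v_j)=\sum_{k\geq0}(f^k)^*\zeta(v_j)-\sum_{k\geq0}(f^k)^*\zeta'(v_j).$$
Thus $\vcal(\dot\lambda)=\mathcal{L}(\zeta,\zeta')$, and $\vcal$ is an isomorphism.
\end{proof}

\end{document}
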